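\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\G}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\vt}{\mathbin{\overline{\otimes}}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Observation}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[Purely infinite algebras without groupoid models]{Diagonal states and purely infinite $C^*$-algebras without groupoid models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
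\maketitle

\section{Introduction}

A presentation of a $C^*$-algebra as the algebra of a twisted \'etale groupoid makes its ideals, traces and KMS states accessible to dynamical methods. By the work of Kumjian and Renault, \cite{Ku}, \cite{Re3}, every Cartan subalgebra provides such a model. All classifiable simple $C^*$-algebras have a Cartan subalgebra, \cite{Li}, and even a $C^*$-diagonal, \cite{ES}.

In the other direction, Li and Renault proved in \cite{LR} that $C^*_r(\mathbb F_n)$ has no Cartan subalgebra. Buss, Garcia and Pacheco found non-separable algebras without any model, \cite{BGP1}, \cite{BGP2}, and asked for a separable one. A simple separable example was then constructed by Fern\'andez Quero, Ioana and Tan, \cite{FIT}. The simple examples in \cite{LR} and \cite{FIT} have a unique trace, and the obstruction lies in the II$_1$ factor of that trace. This method says nothing about algebras without traces. As far as we know, it has been open whether every separable purely infinite simple $C^*$-algebra has a groupoid model, or even a Cartan subalgebra. We show that the answer is no, even for exact algebras which absorb $\cO_2$, and even up to Morita equivalence.

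What replaces the trace is an idea of Christensen and Thomsen, \cite{CT}: \emph{if a KMS state factorises through the conditional expectation onto the functions on the unit space, then the flow fixes these functions and is given by a cocycle.} Matrices illustrate how we shall use it. A strictly positive probability vector $\mu$ defines a state $a\mapsto\sum_i\mu_ia_{ii}$ on $M_n(\mathbb C)$, and this is a KMS state for its own modular flow
$$
\sigma_t(e_{ij})=(\mu_i/\mu_j)^{it}e_{ij}.
$$
The state need not be a trace. But because the flow is diagonal, the diagonal matrices and the unitaries implementing the flow generate a regular abelian subalgebra of the crossed product, and the crossed product does have a trace. The same happens for every quasi-invariant measure on the unit space of a groupoid, and our argument has three steps:
\begin{enumerate}
\item[1)] A non-nuclear groupoid algebra has a diagonal state whose von Neumann algebra is not injective.
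\item[2)] For certain $C^*$-algebras, all non-injective representations come from one fixed factor $M$.
\item[3)] If $M$ is a free product of type III, the modular flows in these representations cannot be the diagonal flows of a groupoid.
\end{enumerate}

A variation of the second step answers Question 8.2 of Phillips and Viola, \cite{PV}: there is a separable purely infinite simple $C^*$-algebra which is not isomorphic to its opposite.

\section{Notation and main results}

All von Neumann algebras have separable predual, apart from biduals. Representations are non-degenerate and act on separable Hilbert spaces. The algebraic, minimal and von Neumann tensor products are denoted by $\odot$, $\otimes$ and $\vt$, and \emph{ucp} means unital and completely positive. We use \cite{BO} for $C^*$-algebras and \cite{Ta} for modular theory.

Let $\G$ be a second countable locally compact Hausdorff \'etale groupoid with unit space $X$ and range and source maps $r,s$. Let $\cL$ be a Fell line bundle over $\G$, which is the same as a twist. The compactly supported continuous sections of $\cL$ form a $*$-algebra under convolution, and $C^*_r(\G,\cL)$ is its reduced completion, cf. \cite{Re3}. Restriction to $X$ defines a conditional expectation $P:C^*_r(\G,\cL)\to C_0(X)$. We call $C^*_r(\G,\cL)$ a \emph{twisted groupoid algebra}. The groupoid is \emph{principal} when $r(g)=s(g)$ implies $g\in X$. A separable $C^*$-algebra with a Cartan subalgebra is a twisted groupoid algebra, and for a $C^*$-diagonal the groupoid is principal, \cite{Ku}, \cite{Re3}.

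Let $M$ be a factor in standard form on $H$, with conjugation $J$, and let $B\subseteq M$ be a weakly dense separable unital $C^*$-subalgebra. We consider the following conditions.
\begin{enumerate}
\item[a)] $B$ is exact.
\item[b)] The map $B\odot B^{\op}\to\mathbb B(H)/\mathbb K(H)$ given by $a\otimes b^{\op}\mapsto aJb^*J$ is continuous for the minimal norm.
\item[c)] There are ucp maps $\Phi_k:B\to B$ which converge pointwise in norm to the identity, each of which is a limit in the completely bounded norm of maps $b\mapsto\sum_{i=1}^m\chi_i(b)b_i$ with $\chi_i\in M_*$ and $b_i\in B$.
\item[d)] $(M,\varphi)=(M_1,\varphi_1)*(M_2,\varphi_2)$ is a free product with respect to faithful normal states, and the centralizer of $\varphi_i$ contains a unitary $u_i$ with $\varphi_i(u_i^n)=0$ for all $n\neq0$, $i=1,2$.
\end{enumerate}

\begin{thm}\label{main}
Assume that a)--d) hold and let $C\neq0$ be a separable nuclear $C^*$-algebra. If $B\otimes C$ is Morita equivalent to $C^*_r(\G,\cL)$, then $M$ is not of type III and $\G$ is not principal.
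\end{thm}

Let $s_j,t_j$, $j\geq0$, be isometries with mutually orthogonal ranges. They generate the Cuntz algebra $\cO_\infty$.

\begin{thm}\label{concrete}
The $C^*$-algebra
$$
B=C^*\left(1,\ s_j+2^{-j}t_j^*\ :\ j\geq0\right)\subseteq\cO_\infty
$$
is exact, simple and purely infinite. For no separable nuclear $C\neq0$ is $B\otimes C$ Morita equivalent to a twisted groupoid algebra. In particular, $B$, $B\otimes\cO_\infty$ and $B\otimes\cO_2$ have no Cartan subalgebras, and neither do their stabilizations.
\end{thm}

\begin{thm}\label{opposite}
There is a separable unital purely infinite simple $C^*$-algebra $A\cong A\otimes\cO_2$ which is not isomorphic to $A^{\op}$.
\end{thm}

Conditions a)--c) are used only in Proposition \ref{reps}, and d) is the hypothesis of Proposition \ref{rigid}. The conclusion of Theorem \ref{main} cannot be improved to exclude all groupoids when $M$ is finite, cf. Example \ref{free}.

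The closest earlier work is on von Neumann algebras. The absence of Cartan subalgebras in factors of type III was proved for free Araki--Woods factors in \cite{HR}, for free products in \cite{BHR}, and for tensor products with free quantum group factors in \cite{Is}. These results do not apply directly here. A Cartan subalgebra of $B$ need not be compatible with the given state on $M$, and its weak closure need not be maximal abelian or the range of a normal expectation. Earlier simple separable algebras not isomorphic to their opposites, \cite{Ph}, \cite{PV}, \cite{FIT}, are stably finite and are recognised through their traces.

\section{Diagonal states on twisted groupoid algebras}

For a Borel probability measure $\mu$ on $X$, set $\nu(Z)=\int_X\#(Z\cap s^{-1}(x))\,d\mu(x)$ for Borel sets $Z\subseteq\G$. The measure $\mu$ is \emph{quasi-invariant} when inversion preserves the $\nu$-null sets. In that case let $M_\mu$ be the von Neumann algebra generated by $C^*_r(\G,\cL)$ acting by left convolution on $L^2(\G,\nu;\cL)$.

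We recall the basic properties of this construction, cf. \cite{FM}, \cite{Re1}. The section $1_X$ is cyclic and separating, so its vector state $\omega_\mu$ is a faithful normal extension of the \emph{diagonal state} $\mu\circ P$. The algebra $M_\mu$ contains $D_\mu=L^\infty(X,\mu)$, and $P$ extends to a normal expectation onto $D_\mu$ which preserves $\omega_\mu$. With $\widehat a=a1_X$ we have
\begin{equation}\label{hat}
\widehat{da}=(d\circ r)\widehat a,\qquad\widehat{ad}=(d\circ s)\widehat a,\qquad\widehat{a^*}(g)=\widehat a(g^{-1})^*
\end{equation}
for $a\in M_\mu$ and $d\in D_\mu$. A Borel section of modulus one over a Borel bisection $S$ defines a partial isometry $v_S\in M_\mu$ from $1_{s(S)}$ to $1_{r(S)}$. These partial isometries generate $M_\mu$, and
\begin{equation}\label{equiv}
P(v_Sav_S^*)=v_SP(a)v_S^*,\qquad a\in M_\mu .
\end{equation}

\begin{lemma}\label{pieces}
Let $D$ be an abelian von Neumann subalgebra of a von Neumann algebra $N$. Let $v\in N$ be a partial isometry with $v^*v,vv^*\in D$ and $vDv^*=Dvv^*$. Then $v=\sum_nw_ne_n$, where the $e_n$ are orthogonal projections in $D$ and the $w_n$ are unitaries normalising $D$.
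\end{lemma}

\begin{proof}
Set $\alpha=\Ad v$ and let $e_0\leq v^*v$ be the largest projection in $D$ such that $\alpha$ is the identity on $De_0$. Every non-zero projection in $D$ under $v^*v-e_0$ majorises a projection $e'\in D$ with $\alpha(e')\neq e'$. One of $e'(1-\alpha(e'))$ and $\alpha^{-1}(\alpha(e')(1-e'))$ is then a non-zero projection $e\leq e'$ with $e\alpha(e)=0$. By maximality, $v^*v-e_0=\sum_{n\geq1}e_n$ with $e_n\alpha(e_n)=0$. Take $w_0=ve_0+1-e_0$ and $w_n=ve_n+e_nv^*+1-e_n-\alpha(e_n)$.
\end{proof}

Let $\omega$ be a faithful normal state on a von Neumann algebra $N$, and $D\subseteq N$ an abelian von Neumann subalgebra. We say that the modular flow $\sigma^\omega$ is \emph{diagonal over $D$} when it fixes $D$ pointwise and $N$ is generated by unitaries $u$ such that
\begin{equation}\label{diag}
uDu^*=D\quad\text{and}\quad u\sigma^\omega_t(u^*)\in D\ \text{ for all }t\in\mathbb R .
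\end{equation}
The first assertion of the next lemma is the measurable form of Propositions 4.1 and 4.4 in \cite{CT}. The resulting description of the modular flow by a Radon--Nikodym cocycle goes back to \cite{FM} and \cite{Re1}.

\begin{lemma}\label{key}
The modular flow of $\omega_\mu$ is diagonal over $D_\mu$. The algebra $D_\mu'\cap M_\mu$ is finite, and it equals $D_\mu$ when $\G$ is principal.
\end{lemma}

\begin{proof}
Write $\omega=\omega_\mu$. For $a\in M_\mu$ and $d\in D_\mu$,
$$
\omega(ad)=\omega(P(a)d)=\omega(dP(a))=\omega(da).
$$
Thus $D_\mu$ lies in the centralizer of $\omega$, which is the fixed point algebra of $\sigma^\omega$. When Lemma \ref{pieces} is applied to $v_S$, the resulting unitaries are again of the form $v_T$. Hence $M_\mu$ is generated by unitaries $u$ which normalise $D_\mu$ and satisfy \eqref{equiv}. For such a unitary,
$$
\omega(u^*au)=\omega(u^*P(a)u)=\int_XhP(a)\,d\mu,
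$$
where $h>0$ is a Radon--Nikodym derivative. The Connes cocycle of $\omega\circ\Ad u^*$ with respect to $\omega$ is therefore $h^{it}$. It is also $u\sigma_t^\omega(u^*)$, and \eqref{diag} follows.

If $a$ commutes with $D_\mu$, then \eqref{hat} shows that $\widehat a$ is supported on $\{g:r(g)=s(g)\}$. When $\G$ is principal this means that $a\in D_\mu$. In general it gives
$$
\omega(a^*a)=\int_X\sum_{r(g)=s(g)=x}|\widehat a(g)|^2\,d\mu(x)=\omega(aa^*),
$$
so $\omega$ is a faithful trace on $D_\mu'\cap M_\mu$.
\end{proof}

For untwisted groupoids the next result is contained in Chapter 6 of \cite{AR}. We include the averaging argument to show that the twist does not affect it.

\begin{prop}\label{measure}
If $C^*_r(\G,\cL)$ is not nuclear, there is a quasi-invariant measure $\mu$ such that $M_\mu$ is not injective.
\end{prop}

\begin{proof}
Assume that every $M_\mu$ is injective, and let $\pi$ be a representation of $A=C^*_r(\G,\cL)$. A $C^*$-algebra with injective bidual is nuclear, so it suffices to show that $\pi(A)'$ is injective.

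By the disintegration theorem, \cite{Re2}, $\pi$ acts on a direct integral $\int^\oplus K_x\,d\mu(x)$ with $\mu$ quasi-invariant, and is the integrated form of a measurable action of the unit vectors $l\in\cL_g$ by unitaries $U_l:K_{s(g)}\to K_{r(g)}$. The map $\gamma_g=\Ad U_l$ depends only on $g$. The commutant $\pi(A)'$ consists of the decomposable operators $T$ with $\gamma_g(T(s(g)))=T(r(g))$ for almost all $g$. The algebra of all decomposable operators is injective, and we construct a projection of norm one from it onto $\pi(A)'$.

Let $\Theta$ be a conditional expectation from $\mathbb B(L^2(\G,\nu;\cL))$ onto $M_\mu$. Regard $F\in L^\infty(\G,\nu)$ as a multiplication operator and set $m(F)=P(\Theta(F))\in D_\mu$. Then $m$ is positive and unital, and $m((d\circ r)F)=dm(F)$ for $d\in D_\mu$. Let $S$ be a Borel bisection. The operator $v_SFv_S^*$ is multiplication by the function $F^S$ which vanishes off $r^{-1}(r(S))$ and satisfies $F^S(hg)=F(g)$ for $h\in S$. By \eqref{equiv},
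\begin{equation}\label{mean}
m(F^S)(r(h))=m(F)(s(h))\quad\text{for almost all }h\in S.
\end{equation}

For a decomposable $T$ and bounded measurable vector fields $\xi,\eta$, set
$$
F_{\xi,\eta}(g)=\left\langle\gamma_g(T(s(g)))\xi(r(g)),\eta(r(g))\right\rangle .
$$
The map $(\xi,\eta)\mapsto m(F_{\xi,\eta})$ is sesquilinear over $D_\mu$, and $|m(F_{\xi,\eta})(x)|\leq\|T\|\|\xi(x)\|\|\eta(x)\|$ almost everywhere. Hence there is a decomposable operator $E(T)$ with $\|E(T)\|\leq\|T\|$ and
$$
\langle E(T)(x)\xi(x),\eta(x)\rangle=m(F_{\xi,\eta})(x).
$$
If $T\in\pi(A)'$, then $F_{\xi,\eta}$ factors through $r$ and $E(T)=T$.

For general $T$, choose a Borel section $l$ of modulus one over $S$. Set $\xi'(s(h))=U_{l(h)}^*\xi(r(h))$ for $h\in S$ and $\xi'=0$ off $s(S)$, and define $\eta'$ in the same way. Then $F_{\xi,\eta}=(F_{\xi',\eta'})^S$ on $r^{-1}(r(S))$, so \eqref{mean} gives $E(T)(r(h))=\gamma_h(E(T)(s(h)))$ for almost all $h\in S$. Countably many bisections cover $\G$, and thus $E(T)\in\pi(A)'$.
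\end{proof}

\section{Conditions on a $C^*$-algebra that exclude a groupoid model}

\subsection{When the non-injective representations come from one factor}\label{standard}

Let $\rho$ be a representation of a unital $C^*$-algebra $A$, and set $N=\rho(A)''$. We write $L^2(\rho)$ for the standard Hilbert space $L^2(N)$, regarded as an $A$-bimodule, that is, as a representation of $A\odot A^{\op}$. For two bimodules, $\mathcal H_1\preccurlyeq\mathcal H_2$ denotes weak containment: every element of $A\odot A^{\op}$ has norm on $\mathcal H_1$ at most its norm on $\mathcal H_2$.

We compare these bimodules by the variational description of the geometric mean of two forms, which originates with Pusz and Woronowicz, \cite{PW}. For $a,y\in A$, $t>0$ and a positive functional $\omega$, set
$$
\kappa(a,t,y)=ty^*y+(a-y)(a-y)^*,\qquad F_\omega(a,t)=\inf_{y\in A}\omega(\kappa(a,t,y)).
$$
As a function of $\omega$ this is increasing, homogeneous, concave and weak* upper semi-continuous. As a function of $a$ it is the square of a seminorm. When $\omega$ is a state and $t\leq t'$,
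\begin{equation}\label{bounds}
F_\omega(a,t)\leq\min\{t,1\}\|a\|^2,\qquad F_\omega(a,t)\leq F_\omega(a,t')\leq\frac{t'}{t}F_\omega(a,t).
\end{equation}
If $A$ is weakly dense in a von Neumann algebra on which $\omega$ is normal, Kaplansky's density theorem shows that the infimum is the same over both algebras.

Suppose that $\omega$ comes from a faithful normal state on $\rho(A)''$, with vector $\xi$ in the positive cone and modular operator $\Delta$. Then
$$
\omega(\kappa(a,t,y))=t\|y\xi\|^2+\|\Delta^{1/2}(a\xi-y\xi)\|^2,
$$
and $A\xi$ is a core for $\Delta^{1/2}$. By the spectral theorem, $F_\omega(a,t)=\langle t\Delta(t+\Delta)^{-1}a\xi,a\xi\rangle$. Since $\xi a=\Delta^{1/2}a\xi$, integration gives
\begin{equation}\label{PW}
\langle a\xi,\xi a\rangle=\frac1\pi\int_0^\infty F_\omega(a,t)\,t^{-3/2}\,dt .
\end{equation}

\begin{lemma}\label{weak}
Let $A$ be a weakly dense unital $C^*$-subalgebra of a von Neumann algebra $\cM$. Let $\rho$ be a representation of $A$, and $\omega$ a state on $A$ which comes from a faithful normal state on $\rho(A)''$. Assume that a net of normal states $\omega_i$ on $\cM$ converges pointwise on $A$ to $\omega$, and that $\liminf_iF_{\omega_i}(a,t)\geq F_\omega(a,t)$ for all $a\in A$, $t>0$. Then $L^2(\rho)\preccurlyeq L^2(\cM)$.
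\end{lemma}

\begin{proof}
By passing to $(1-\epsilon)\omega_i+\epsilon\chi$, with $\chi$ a faithful normal state and $\epsilon\to0$, we may assume that the $\omega_i$ are faithful. Let $\xi_i\in L^2(\cM)$ and $\xi\in L^2(\rho)$ be the corresponding vectors. Upper semi-continuity gives $F_{\omega_i}(a,t)\to F_\omega(a,t)$. By \eqref{bounds} the convergence is locally uniform in $t$, and the tails of the integrals in \eqref{PW} are uniformly small. Thus $\langle a\xi_i,\xi_ia\rangle\to\langle a\xi,\xi a\rangle$. Polarization yields $\langle a\xi_ib,\xi_i\rangle\to\langle a\xi b,\xi\rangle$ for all $a,b\in A$. This proves the lemma, because $\xi$ is cyclic.
\end{proof}

\begin{lemma}\label{split}
Let $B$ be a weakly dense unital $C^*$-subalgebra of a factor $M$, and set $H=L^2(M)$. Let $C$ be unital and nuclear, $\rho$ a representation of $B\otimes C$, and $N=\rho(B\otimes C)''$. There is a central projection $z\in N$ such that $Nz\cong M\vt Q$ with $Q$ injective or zero, and such that the $B$-bimodule $(1-z)L^2(\rho)$ contains no copy of $H$.
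\end{lemma}

\begin{proof}
The $B$-bimodule $H$ is irreducible since $M$ is a factor. Let $z$ be the projection onto the closed span of all copies of $H$ in $L^2(\rho)$. It commutes with the two actions of $B$ and with every operator commuting with them, in particular with the two actions of $C$. Hence $z\in N\cap N'$. On $zL^2(\rho)\cong H\otimes K$ the left action of $B$ generates $M\otimes1$. The left action of $C$ generates an algebra of the form $1\otimes Q$, and $Q$ is injective because $C$ is nuclear.
\end{proof}

The use of exactness together with b) in the next proof follows Ozawa, \cite{Oz}.

\begin{prop}\label{reps}
Assume a), b) and c). Let $C$ be separable and nuclear and $\rho$ a representation of $B\otimes C$. If $\rho(B\otimes C)''$ is not injective, it has a direct summand $M\vt Q$ with $Q\neq0$ injective.
\end{prop}

\begin{proof}
Adjoining a unit to $C$ does not change the von Neumann algebra, and quotients of nuclear algebras are nuclear. We may therefore assume that $C$ is unital and identify it with $\rho(1\otimes C)$. Set $A=B\otimes C$, $N=\rho(A)''$ and $Q_0=\rho(1\otimes C)''$. Then $A$ is weakly dense in $M\vt Q_0$.

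Let $\omega$ be a state on $A$ coming from a faithful normal state on $N$, and set $\omega_k=\omega\circ(\Phi_k\otimes\id)$. By c), $\omega_k$ is a norm limit of functionals $\sum_i\chi_i\otimes\omega(b_i\otimes\,\cdot\,)$. These are normal on $M\vt Q_0$, so $\omega_k$ extends to a normal state. The Schwarz inequality for $\Phi_k\otimes\id$ gives
$$
F_{\omega_k}(a,t)\geq F_\omega\left((\Phi_k\otimes\id)(a),t\right)\longrightarrow F_\omega(a,t).
$$
By Lemma \ref{weak}, $L^2(\rho)\preccurlyeq H\otimes L^2(Q_0)$. In particular the action of $B\odot B^{\op}$ on $L^2(\rho)$ defines a representation of $\mathfrak B=C^*(B,JBJ)\subseteq\mathbb B(H)$.

Let $z$ be as in Lemma \ref{split}. It remains to show that $N_1=N(1-z)$ is injective. Since $\mathfrak B$ is irreducible, $\mathfrak B\cap\mathbb K(H)$ is $0$ or $\mathbb K(H)$, and a representation which does not vanish on this ideal contains $H$. The representation on $L^2(N_1)=(1-z)L^2(\rho)$ therefore vanishes on it. By b), $B\odot B^{\op}$ acts on $L^2(N_1)$ continuously for the minimal norm. This action commutes with that of the nuclear algebra $C\otimes C^{\op}$, so $L^2(N_1)$ is a representation of $A\otimes A^{\op}$.

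The algebra $A$ is exact. By Kirchberg's theorem the canonical map $A^{**}\odot(A^{\op})^{**}\to(A\otimes A^{\op})^{**}$ is then continuous for the minimal norm, see Sections 9.2 and 9.3 in \cite{BO}. It follows that the product map $N_1\odot N_1'\to\mathbb B(L^2(N_1))$ is continuous for the minimal norm. This means that $N_1$ is semidiscrete, and hence injective.
\end{proof}

\subsection{Diagonal modular flows on free products}

We need two known results. Let $\mathcal P$ be a von Neumann algebra with a faithful normal finite trace, $p\in\mathcal P$ a non-zero projection, and $\mathcal A\subseteq p\mathcal Pp$ and $\mathcal P_0\subseteq\mathcal P$ von Neumann subalgebras. Following Popa, one writes $\mathcal A\prec\mathcal P_0$ when there is no net of unitaries $a_i\in\mathcal A$ with $\|E_{\mathcal P_0}(xa_iy)\|_2\to0$ for all $x,y\in\mathcal P$. If the relation holds for a corner of $\mathcal A$, it holds for $\mathcal A$.

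\begin{enumerate}
\item[(V)] (Theorem A in \cite{Va}, which improves a theorem of Ioana, \cite{Io}.) Let $\mathcal P=\mathcal P_1*_{\mathcal P_0}\mathcal P_2$ be a tracial amalgamated free product with $\mathcal P_0$ injective. Let $\mathcal A\subseteq p\mathcal Pp$ be abelian, and let $\mathcal R$ be the algebra generated by its unitary normaliser in $p\mathcal Pp$. Then $\mathcal A\prec\mathcal P_0$, or $\mathcal R\prec\mathcal P_k$ for some $k\in\{1,2\}$, or $\mathcal R$ is injective.
\item[(HI)] (Theorem 4.3 in \cite{HI}.) Let $D,Q\subseteq\cM$ be ranges of faithful normal conditional expectations, with $D$ abelian. Assume that there is no net of unitaries $d_i\in D$ with $E_Q(ad_ib)\to0$ $*$-strongly for all $a,b\in\cM$. Then there are projections $e\in D$ and $f\in Q$, a unital normal homomorphism $\theta:De\to fQf$ and a non-zero partial isometry $v\in e\cM f$ such that $dv=v\theta(d)$ for $d\in De$.
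\end{enumerate}

The method of applying tracial theorems in finite corners of the continuous core is taken from \cite{HR}, \cite{BHR} and \cite{HU}. Here we cannot assume that $D$ is maximal abelian. It is the diagonality of the flow which gives a regular abelian subalgebra of the core.

\begin{prop}\label{rigid}
Let $M$ be a factor satisfying d), let $Q\neq0$ be injective, and set $\cM=M\vt Q$. Let $\omega$ be a faithful normal state on $\cM$ whose modular flow is diagonal over $D$. Then $D'\cap\cM$ is not abelian, and if $M$ is of type III it is not finite.
\end{prop}

\begin{proof}
Realise the hyperfinite II$_\infty$ factor $R$ as $M_\mu$ for a principal groupoid. By Lemma \ref{key} we may replace $(\cM,\omega,D)$ with its tensor product with $(R,\omega_\mu,D_\mu)$. This only tensors $D'\cap\cM$ with an abelian algebra. We may thus assume that $Q\cong Q\vt R$.

Fix a faithful normal state $\psi$ on $Q$. Let $\cN$ be the crossed product of $\cM$ by the modular flow of $\varphi\otimes\psi$, with implementing unitaries $\lambda(t)$ and canonical trace $\Tr$. Let $\cN_0,\cN_1,\cN_2\subseteq\cN$ be the crossed products of $Q$, $M_1\vt Q$ and $M_2\vt Q$. The trace is semifinite on each of them. The trace preserving expectations $E_k:\cN\to\cN_k$ extend $E_Q=\varphi\otimes\id$, $E_{M_1}\otimes\id$ and $E_{M_2}\otimes\id$, and $\cN=\cN_1*_{\cN_0}\cN_2$ by Theorem 5.1 in \cite{Ue}.

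The crossed product does not depend on the state. So $\cN$ is also generated by $\cM$ and a unitary group $\lambda_\omega(t)$ implementing $\sigma^\omega$, and $\Tr$ is semifinite on $\{\lambda_\omega(t)\}''$. Let $\widetilde D$ be generated by $D$ and the $\lambda_\omega(t)$. It is abelian because $\sigma^\omega$ fixes $D$. When $u$ satisfies \eqref{diag}, so does $u^*$, and
$$
u\lambda_\omega(t)u^*=u\sigma_t^\omega(u^*)\lambda_\omega(t)\in\widetilde D.
$$
Hence the normaliser of $\widetilde D$ generates $\cN$. Choose a non-zero projection $p_0\in\widetilde D$ of finite trace. Lemma \ref{pieces}, applied to $p_0up_0$ for $u$ in this normaliser, shows that the normaliser of $\widetilde Dp_0$ generates $p_0\cN p_0$.

The algebra $\cN_0$ is injective and of type II$_\infty$. It therefore contains a sequence of mutually orthogonal equivalent projections $q_1,q_2,\dots$ of finite trace with sum $1$. For some $n$ there is a central projection $z\in\cN$ with $0\neq p_0z\precsim q_1+\dots+q_n$. Indeed, otherwise the comparison theorem would give $n\Tr(q_1z_0)\leq\Tr(p_0)$ for all $n$, where $z_0$ is the central support of $p_0$, although $q_1z_0\neq0$. Set $q=q_1+\dots+q_n$, and choose $w\in\cN$ with $w^*w=p_0z$ and $p=ww^*\leq q$. Splitting off matrix units in $\cN_0$, we see that
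$$
q\cN q=q\cN_1q*_{q\cN_0q}q\cN_2q
$$
is a tracial amalgamated free product. The abelian algebra $\mathcal A=w\widetilde Dw^*$ has a normaliser which generates $p\cN p$.

Let $M^0$ be the $*$-algebra generated by $M_1$ and $M_2$.

\begin{obs}\label{approx}
Let $(a_i)$ be a bounded net in $\cM$ and $k\in\{0,1,2\}$. If $E_k(xa_iy)\to0$ strongly for all $x,y\in M^0\odot Q$, then $\|E_k(qxa_iyq)\|_2\to0$ for all $x,y\in\cN$.
\end{obs}

When $x=\lambda(s)x_0$ and $y=y_0\lambda(t)$ with $x_0,y_0\in M^0\odot Q$, the norm in question is at most $\|E_k(x_0a_iy_0)\lambda(t)q\|_2$, which tends to $0$. Elements of either form span a weakly dense $*$-subalgebra of $\cN$. The general case follows from Kaplansky's theorem and the estimate
$$
\|qxa_iyq-qx'a_iy'q\|_2\leq\|a_i\|\left(\|q(x-x')\|_2\|y\|+\|x'\|\|(y-y')q\|_2\right).
$$

We now exclude two of the alternatives in (V). The unitaries $u_1,u_2$ from d) generate a copy of $L(\mathbb F_2)$ in the centralizer of $\varphi$, and this copy commutes with $\cN_0$. For every non-zero central projection $z'\in\cN$, the finite algebra $q\cN qz'$ therefore contains a copy of $L(\mathbb F_2)$. Thus $\cN$ has no injective summand, and $p\cN p$ is not injective.

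Next let $x=x'a$ and $y=by'$, where $a,b\in M_2$, where $x'$ is $1$ or a reduced word ending in $M_1$, and where $y'$ is $1$ or a reduced word beginning in $M_1$. Elements of either form span $M^0$. Since $u_2^n\to0$ weakly, freeness gives
$$
E_{M_1}(xu_2^ny)=\varphi(au_2^nb)E_{M_1}(x'y')\longrightarrow0 .
$$
By Observation \ref{approx}, the unitaries $u_2^nq$ show that $q\cN q\not\prec q\cN_1q$. Hence $p\cN p\not\prec q\cN_1q$, and by symmetry $p\cN p\not\prec q\cN_2q$.

It follows from (V) that $\mathcal A\prec q\cN_0q$. Note that $D$ is the range of a faithful normal expectation, since it is fixed by $\sigma^\omega$. If there were a net $(d_i)$ as in (HI), Observation \ref{approx} would show that the unitaries $wd_iw^*\in\mathcal A$ contradict $\mathcal A\prec q\cN_0q$. We therefore obtain $e,f,\theta$ and $v$ as in (HI).

Set $Q_1=\theta(De)'\cap fQf$, so that $\theta(De)'\cap f\cM f=M\vt Q_1$. The relation $dv=v\theta(d)$ implies that $vv^*\in D'\cap\cM$, that $v^*v\in M\vt Q_1$, and that $\Ad v^*$ is an isomorphism
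$$
vv^*(D'\cap\cM)vv^*\ \cong\ v^*v(M\vt Q_1)v^*v .
$$
The factor $M$ is not injective, since it has an expectation onto $L(\mathbb F_2)$. In particular it is not of type I, so $M\vt Q_1$ has no non-zero abelian corner. If $M$ is of type III, then $M\vt Q_1$ has no non-zero finite corner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Morita equivalent separable $C^*$-algebras are stably isomorphic. Replace $C$ with $C\otimes\mathbb K$, and $\G$ with its product with the principal groupoid $\mathbb N\times\mathbb N$. We may then assume that $B\otimes C=C^*_r(\G,\cL)$. This algebra is not nuclear, because $M$ is not injective. By Proposition \ref{measure} some $M_\mu$ is not injective. By Proposition \ref{reps} there is a non-zero central projection $z\in M_\mu$ with $M_\mu z\cong M\vt Q$ and $Q$ injective.

By Lemma \ref{key}, the normalised restriction of $\omega_\mu$ to $M_\mu z$ has a modular flow which is diagonal over $D_\mu z$. The relative commutant of $D_\mu z$ is $(D_\mu'\cap M_\mu)z$. It is finite, and it is abelian if $\G$ is principal. Both conclusions now follow from Proposition \ref{rigid}.
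\end{proof}

\begin{example}\label{free}
Let $B=C^*_r(\mathbb F_n)$ and $M=L(\mathbb F_n)$, where $2\leq n<\infty$. Conditions a) and d) hold, and b) is the theorem of Akemann and Ostrand, \cite{AO}. For c), use Haagerup's ucp maps $\Phi_k=\sum_de^{-d/k}\Pi_d$, \cite{Ha}, where $\Pi_d$ is the projection onto the words of length $d$. The completely bounded norm of $\Pi_d$ grows at most linearly in $d$, see Section 12.3 in \cite{BO}. Thus $C^*_r(\mathbb F_n)\otimes C$ has no $C^*$-diagonal for any separable nuclear $C\neq0$, for instance $C=\cO_2$. On the other hand $C^*_r(\mathbb F_n)\otimes\cO_2$ is a groupoid algebra, so conditions a)--d) alone do not exclude all models.
\end{example}

\section{Applications to purely infinite $C^*$-algebras}

\subsection{A subalgebra of $\cO_\infty$ with no groupoid model}

Let $\mathfrak h$ be a Hilbert space with orthonormal basis $e_j,f_j$, $j\geq0$. Let $H$ be its full Fock space, with vacuum vector $\Omega$. The finite words in the letters $e_j,f_j$ form an orthonormal basis of $H$. Write $\ell(\xi)$ and $\ell'(\xi)$ for the left and right creation operators. We may take $s_j=\ell(e_j)$ and $t_j=\ell(f_j)$, so that the algebra $B$ in Theorem \ref{concrete} is generated by $1$ and
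$$
c_j=\ell(e_j)+2^{-j}\ell(f_j)^*,\qquad j\geq0.
$$
These are Shlyakhtenko's generalized circular elements, and we take the following facts from \cite{Sh}. The algebra $M=B''$ is the free Araki--Woods factor of type III$_{1/4}$. The vector $\Omega$ is cyclic and separating, and we denote its state by $\varphi$. The conjugation $J$ reverses words and interchanges $e_j$ and $f_j$. The algebras generated by $\operatorname{Re}c_0$, $\operatorname{Im}c_0$, $c_1,c_2,\dots$ are free, and $\operatorname{Re}c_0$ and $\operatorname{Im}c_0$ are semicircular elements in the centralizer of $\varphi$.

The next lemma is essentially known, cf. \cite{Sh}, \cite{HR} and Appendix C in \cite{HI}. We give the short proof.

\begin{lemma}\label{fock}
The pair $B\subseteq M$ satisfies a)--d).
\end{lemma}

\begin{proof}
Condition a) holds because $B\subseteq\cO_\infty$. The algebra $JBJ$ lies in the $C^*$-algebra generated by the $\ell'(\xi)$. We have $[\ell(\xi),\ell'(\eta)]=0$, and $[\ell(\xi)^*,\ell'(\eta)]$ has rank at most one. So $JBJ$ commutes modulo compact operators with the nuclear algebra $\cO_\infty$, which gives b). For d), let $M_1$ be generated by $\operatorname{Re}c_0$ and $M_2$ by the other generators. The unitaries $u_1,u_2$ exist because the semicircle law has no atoms.

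For c), set $e_j^\sharp=2^{-j}f_j$ and $f_j^\sharp=2^je_j$. For a word $w=\xi_1\cdots\xi_d$, set
$$
W(w)=\sum_{m=0}^d\ell(\xi_1)\cdots\ell(\xi_m)\,\ell(\xi_{m+1}^\sharp)^*\cdots\ell(\xi_d^\sharp)^* .
$$
Then $W(w)\Omega=w$, $W(e_j)=c_j$ and $W(f_j)=2^jc_j^*$. For letters $\xi,\eta$ we have $W(\xi)W(\eta w)=W(\xi\eta w)+\langle\eta,\xi^\sharp\rangle W(w)$. Hence the $W(w)$ span the unital $*$-algebra $B^0$ generated by the $c_j$. Let $\Pi_d$ be the projection of $B^0$ which keeps the $W(w)$ with $|w|=d$.

We claim that $\|\Pi_d\|_{cb}\leq2(d+1)$. Write a matrix $x$ over $B^0$ as a finite sum $\sum a_{\alpha\beta}\otimes\ell_\alpha\ell_\beta^*$, where $\ell_\alpha$ creates the word $\alpha$ on the left. Summing over all letters $\xi$, we find
$$
x-\sum_\xi(1\otimes\ell'(\xi))\,x\,(1\otimes\ell'(\xi))^*=\sum a_{\alpha\beta}\otimes e_{\alpha\beta},
$$
where the $e_{\alpha\beta}$ are the matrix units of $H$. This operator has norm at most $2\|x\|$, and so does its block with $|\alpha|=m$ and $|\beta|=n$. The block has the same norm as $\sum_{|\alpha|=m,|\beta|=n}a_{\alpha\beta}\otimes\ell_\alpha\ell_\beta^*$, which is an amplification of it. Summing over $m+n=d$ proves the claim.

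For a contraction $T$ on $\mathfrak h$ there is a ucp map $\Gamma(T)$ on $\cO_\infty$ which applies $T$ to every vector in a monomial $\ell(\xi_1)\cdots\ell(\xi_m)\ell(\eta_1)^*\cdots\ell(\eta_n)^*$. To obtain it, dilate $T$ to an isometry $V:\mathfrak h\to\mathfrak h\oplus\mathfrak h$, apply the homomorphism $\ell(\xi)\mapsto\ell(V\xi)$, and compress to the Fock space of $\mathfrak h\oplus0$. Let $p_k$ be the projection onto the span of $e_j,f_j$, $j\leq k$. On $B$,
$$
\Phi_k=\Gamma(e^{-1/k}p_k)=\sum_{d\geq0}e^{-d/k}\,\Gamma(p_k)\Pi_d ,
$$
and the series converges in the completely bounded norm. Moreover $\Gamma(p_k)\Pi_d(x)=\sum_w\langle x\Omega,w\rangle W(w)$, where $w$ runs over the finitely many words of length $d$ with indices at most $k$. Finally, $\Phi_k(W(w))\to W(w)$ for every $w$. This proves c).
\end{proof}

\begin{proof}[Proof of Theorem \ref{concrete}]
If $a\in B^0$, then $\ell(e_j)^*a\ell(e_j)=\varphi(a)1$ for all large $j$. Since $\|c_j-\ell(e_j)\|=2^{-j}$, it follows that
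$$
\lim_{j\to\infty}c_j^*ac_j=\varphi(a)1\qquad\text{for all }a\in B.
$$
The state $\varphi$ is faithful. So for every non-zero positive $a\in B$ some $c_j^*ac_j$ is invertible, and $x^*ax=1$ for some $x\in B$. Thus $B$ is simple and purely infinite. The rest follows from Lemma \ref{fock} and Theorem \ref{main}, since $M$ is of type III.
\end{proof}

\subsection{A purely infinite algebra not isomorphic to its opposite}

The lemmas of Section \ref{standard} can also be used without a)--c), provided that $B$ is chosen large enough. Represent $\cO_2$ irreducibly on a Hilbert space $K$. Let $M$ be a full II$_1$ factor, and set $H=L^2(M)$ and $\cM=M\vt\mathbb B(K)$.

The convexity argument in the next proof is a version of one from Haagerup's work on self-polar forms, cf. Chapter 23 of \cite{Pi}. The passage to a separable subalgebra follows \cite{Bl} and \cite{Ph}.

\begin{prop}\label{large}
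There is a weakly dense separable simple unital $C^*$-subalgebra $B\subseteq M$ such that
\begin{enumerate}
\item[i)] $\mathbb K(H)\subseteq C^*(B,JBJ)$, and
\item[ii)] $L^2(\rho)\preccurlyeq L^2(\cM)$ for every representation $\rho$ of $B\otimes\cO_2$.
\end{enumerate}
\end{prop}

\begin{proof}
For $h=h^*$ and $a_1,\dots,a_m$ in $M\otimes\cO_2$, and numbers $t_1,\dots,t_m>0$, consider the inequality
\begin{equation}\tag{$I_\epsilon$}
h+\sum_{j=1}^m\kappa(a_j,t_j,y_j)\leq\epsilon1
\end{equation}
in the unknowns $y_j$. Every solution satisfies $t_j\|y_j\|^2\leq\|h\|+\epsilon$.

If $(I_0)$ has a solution in $\cM$, then $(I_\epsilon)$ has one in $M\otimes\cO_2$ for every $\epsilon>0$. To see this, use nuclearity to find normal ucp maps $\alpha:\mathbb B(K)\to M_n(\mathbb C)$ and ucp maps $\beta:M_n(\mathbb C)\to\cO_2$ such that $\beta\alpha$ approximates the identity pointwise on $\cO_2$. Then apply $\id\otimes\beta\alpha$ to $(I_0)$ and use the Schwarz inequality.

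By Theorem 2.1 in \cite{Co}, fullness implies that $\mathbb K(H)\subseteq C^*(M,JMJ)$. So some weakly dense separable unital subalgebra $B_0\subseteq M$ satisfies i). Every separable subalgebra of the simple $C^*$-algebra $M$ lies in a separable simple one, \cite{Bl}. We can therefore choose separable simple algebras $B_1\subseteq B_2\subseteq\cdots$ containing $B_0$ as follows. Given $B_n$, fix for each $m$ a countable dense set of data $(h,a_j,t_j)$ from $B_n\otimes\cO_2$. Whenever $(I_0)$ is solvable in $\cM$ for one of these, we require that $(I_\epsilon)$ is solvable in $B_{n+1}\otimes\cO_2$ for all rational $\epsilon>0$. Let $B$ be the closure of $\bigcup_nB_n$ and set $A=B\otimes\cO_2$. Then $B$ is simple and satisfies i).

\begin{obs}\label{solve}
If the data lie in $A$ and $(I_0)$ is solvable in $\cM$, then $(I_\epsilon)$ is solvable in $A$ for all $\epsilon>0$.
\end{obs}

Indeed, $(I_0)$ is solvable for all data close enough to $(h-\epsilon/3,a_j,t_j)$. Choose such data in one of the countable sets, and solve $(I_{\epsilon/3})$ for them in $A$. Because of the norm bound on solutions, this solves the original $(I_\epsilon)$ when the approximation is good enough.

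Let $\omega$ be a state on $A$. Fix $a_j\in A$ and $t_j>0$ for $j\leq m$, and write $F_\chi=\sum_jF_\chi(a_j,t_j)$. We claim that $(\omega,F_\omega)$ lies in the weak* closure of the convex set
$$
\left\{(\chi|_A,c):\ \chi\text{ a normal state on }\cM,\ c\leq F_\chi\right\}.
$$
Assume not, and separate by a functional $(\chi,c)\mapsto\chi(h)+\delta c$ with $h=h^*\in A$. Then $\delta\geq0$, and $\delta\neq0$ because the normal states are weak* dense in the state space of $A$. After scaling and adding a constant to $h$, we have
\begin{equation}\label{sep}
\chi(h)+F_\chi\leq0<\omega(h)+F_\omega
\end{equation}
for all normal states $\chi$.

Let $\mathcal T$ be the set of self-adjoint $x\in\cM$ such that $x\geq\sum_j\kappa(a_j,t_j,y_j)$ for some $y_j\in\cM$. It is convex. For a bounded net in $\mathcal T$ the corresponding $y_j$ are bounded, and $y\mapsto\chi(\kappa(a,t,y))$ is weak* lower semi-continuous for every normal state $\chi$. Hence $\mathcal T$ is weak* closed by the Krein--\v Smulian theorem. If $-h\notin\mathcal T$, there is a normal hermitian functional $\chi$ with $\chi(-h)<\inf\chi(\mathcal T)$. It is positive, because $\mathcal T+\cM_+\subseteq\mathcal T$, and after normalisation it violates the first inequality in \eqref{sep}. So $-h\in\mathcal T$, which says that $(I_0)$ is solvable in $\cM$. Observation \ref{solve} now gives $\omega(h)+F_\omega\leq0$. This contradicts \eqref{sep} and proves the claim.

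Thus there are normal states $\chi_i\to\omega$ with $\liminf_iF_{\chi_i}\geq F_\omega$. Each of the $m$ summands is upper semi-continuous, so $F_{\chi_i}(a_j,t_j)\to F_\omega(a_j,t_j)$ for every $j$. The finite family $(a_j,t_j)$ was arbitrary. Hence there is a net as required in Lemma \ref{weak}, and ii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{opposite}]
By Theorem B and Corollary D in \cite{FIT} there is a II$_1$ factor $M$ with separable predual and the following properties. A unital embedding of $M$ into an amplification $M^t$ exists only when $t\in\mathbb N$, every automorphism of $M$ is inner, and $M^{\op}$ does not embed into $M$. In particular the inner automorphisms form a closed subgroup, so $M$ is full. Furthermore,
\begin{equation}\label{notop}
M^{\op}\not\cong M^t\qquad\text{for all }t>0.
\end{equation}
Indeed, an isomorphism would give $M\cong M^{t^2}$ and $M\cong M^{t^{-2}}$. This forces $t=1$, which is impossible.

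Let $B\subseteq M$ be as in Proposition \ref{large}. Then $A=B\otimes\cO_2$ is separable, unital, simple and purely infinite, and $A\cong A\otimes\cO_2$. Suppose that $A\cong A^{\op}$. Composing with the inclusion $A^{\op}\subseteq\cM^{\op}$ gives a representation $\rho$ of $A$ with
$$
\rho(A)''\cong M^{\op}\vt\mathbb B(K).
$$
By ii) we have $L^2(\rho)\preccurlyeq L^2(\cM)$. Property ii) also holds for $A^{\op}\subseteq\cM^{\op}$, because taking opposites only interchanges the left and right actions. Transported to $A$, it gives $L^2(\cM)\preccurlyeq L^2(\rho)$.

As a $B$-bimodule, $L^2(\cM)$ is a multiple of $H$. Hence $L^2(\rho)$ defines a faithful representation of $C^*(B,JBJ)$. By i) this representation is non-zero on $\mathbb K(H)$, so it contains $H$. Since $\rho(A)''$ is a factor, Lemma \ref{split} yields
$$
M^{\op}\vt\mathbb B(K)\cong M\vt Q
$$
for an injective factor $Q$, which must be semifinite. If $Q$ were of type II, an amplification of the full factor $M^{\op}$ would have the hyperfinite II$_1$ factor as a tensor factor, which is impossible. So $Q$ is of type I, and this contradicts \eqref{notop}.
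\end{proof}

\begin{remark}
The algebras in Theorems \ref{concrete} and \ref{opposite} are not nuclear, and the proofs depend on this. They have no bearing on the existence of Cartan subalgebras in Kirchberg algebras, which is tied to the UCT problem, \cite{BL}. We also do not know whether $C^*_r(\mathbb F_2)\otimes\cO_2$ has a Cartan subalgebra. By Example \ref{free}, such a subalgebra cannot be a $C^*$-diagonal.
\end{remark}

\end{document}
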